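# The smallest nontrivial blocking sets of PG(2,p)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blokhuis proved in 1994 that a blocking set of PG(2,p), p prime, that contains no line has at least 3(p+1)/2 points. The sets attaining this bound have been classified only for p < 41, or under the assumption that they are of Rédei type. We prove that for every prime p ≥ 23 the projective triangle is the only one. This completes the classification for all primes.

## 1. Introduction

A *blocking set* of PG(2,p) is a point set meeting every line. It is *nontrivial* if it contains no line. For an odd prime p, the *projective triangle*
$$\{(0:1:-s^2),\ (1:-s^2:0),\ (-s^2:0:1)\ :\ s\in\mathbb F_p\}$$
is a nontrivial blocking set of size 3(p+1)/2. The best previous results on sets of this size are the following.

* **Blokhuis [1].** Every nontrivial blocking set of PG(2,p) has at least 3(p+1)/2 points. If equality holds, each of its points lies on exactly (p−1)/2 tangents.
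* **Lovász and Schrijver [6].** A nontrivial blocking set of size 3(p+1)/2 with (p+3)/2 collinear points, that is, one of *Rédei type*, is projectively equivalent to the projective triangle.
* **Blokhuis, Brouwer and Wilbrink [2].** For p < 41, the only other nontrivial blocking sets of size 3(p+1)/2 are, up to projective equivalence, one for p = 7 and one for p = 13. This classification is computer-assisted.

To our knowledge, the equality case of Blokhuis's theorem has remained open for p ≥ 41. Two recent advances concern neighbouring questions. Csajbók [4] extends the Lovász–Schrijver theorem to all odd prime powers q, still for Rédei type. Sziklai's work on the linearity conjecture [10] concerns sets of size less than 3(q+1)/2, which are trivial when q is prime.

**Theorem.** *Let p ≥ 23 be prime. Every nontrivial blocking set of PG(2,p) of size 3(p+1)/2 is projectively equivalent to the projective triangle.*

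The proof uses no computation. Together with [2] for p ≤ 19, it gives the complete answer.

**Corollary A.** *For every odd prime p, the smallest nontrivial blocking sets of PG(2,p) are the projective triangles, together with one further projective equivalence class for p = 7 and one for p = 13.*

The next consequence improves by one the bound that follows from [1].

**Corollary B.** *Let p ≥ 17 be prime. A maximal partial line spread of PG(3,p) that is not a spread has at most $p^2+1-(p+5)/2$ lines.*

**Method.** Our counting step resembles the strategy that Héger and Nagy [5] use for dominating sets, which couple a set of points with a set of lines. They first remove the configurations with a long secant. They then combine the standard counting equations into a weighted sum that leaves only a few local types, and exclude these types. Their paper uses Blokhuis's bound but does not consider its equality case.

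At size 3(p+1)/2, we dualize and couple the resulting set of lines with a set of points, their *poles*. A weighted count then produces a line whose pole lies on at most five lines of the set. We exclude such lines by studying binary forms of degree at most three.

Several ingredients have precedents. Lemma 1 is essentially Blokhuis's argument. A determinant representation like (1) is used in [10]. Regarding it as a vector field of degree d with 3d invariant lines is suggested by the reduced convex foliations of Marín and Pereira [7]. Lemma 2 is related to the centroid lines of [4]. The term "quasi-invariant" is borrowed from the work of Chalykh and Veselov on reflection groups.

## 2. The dual configuration

Throughout Sections 2–7, p ≥ 23 and d = (p+1)/2. Thus d ≥ 12, and d = 1/2 in $\mathbb F_p$. We use the same letter for a line and for a linear form defining it. An identity "on L" means a polynomial identity after restriction to L. Coordinates are over $\mathbb F_p$ unless stated otherwise.

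Dually, let $\mathcal A$ be a set of 3d lines that covers all points of PG(2,p) and does not contain all lines through a point. By [1], no proper subset of $\mathcal A$ covers the plane. Let $m_P$ be the number of lines of $\mathcal A$ through P.

Take a line through P that is not in $\mathcal A$. Covering its other p points requires p lines missing P, so $m_P\le 3d-p=d+1$. If equality holds for some P, the Theorem follows from [6]. **We therefore assume that $m_P\le d$ for all P, and derive a contradiction.**

Call P a *vertex* if $m_P\ge2$ and a *node* if $m_P=2$. Two lines of $\mathcal A$ are *neighbours* if they meet in a node. Let $\delta_L$ be the number of nodes on L.

The ideal generated by the forms vanishing on all points of PG(2,p) is generated by the 2×2 minors of the matrix with rows $\mathbf x=(x,y,z)$ and $\mathbf x^p=(x^p,y^p,z^p)$; see [8]. Hence
$$R:=\prod_{L\in\mathcal A}L=\det(\mathbf x,f,\mathbf x^p)\tag{1}$$
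for a vector $f=(f_1,f_2,f_3)$ of forms of degree d. We fix f and transform it as a vector field under coordinate changes. Then (1) holds in all coordinates, after rescaling R.

Let $L\in\mathcal A$, and choose coordinates with $L=\{y=0\}$. Setting y = 0 in (1) shows that y divides $f_2$. So
$$f_L=f-\frac{L(f)}{L}\,\mathbf x$$
is a polynomial vector field, defined independently of coordinates. In our coordinates $f_L=(h,0,g)$, and
$$R/y=x^pg-z^ph-y^{p-1}(xg-zh).$$
Write $g=g_0+yg_1+\cdots$ and $h=h_0+yh_1+\cdots$, where $g_i,h_i$ are forms in x and z. Put
$$\mu=x^pg_0-z^ph_0,\qquad \lambda=xg_0-zh_0,\qquad W=\partial_xg_0\,\partial_zh_0-\partial_zg_0\,\partial_xh_0 .$$
The form μ is the restriction of R/y to L. Its zeros are therefore the vertices $P\in L$, with multiplicities $m_P-1$.

**Lemma 1.** *The forms $g_0,h_0$ are coprime. The line L contains exactly d+1 vertices, and these are the zeros of λ, all simple. The form W has order $m_P-2$ at each vertex $P\in L$ and has no other zeros.*

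*Proof.* The forms λ and μ agree at rational points. Some rational point of L lies on no other line of $\mathcal A$, so λ ≠ 0.

Divide $g_0,h_0$ by their greatest common divisor to obtain $\tilde g,\tilde h$ of degree r ≤ d. Define $\tilde\mu,\tilde\lambda,\tilde W$ from them as above. If r = 0, then μ has a zero of multiplicity at least p, which is impossible. So $\tilde h/\tilde g$ has degree r with 1 ≤ r < p, and its derivative is nonzero. In the chart z = 1,
$$\tilde g\tilde\mu'-\tilde g'\tilde\mu=\tilde g'\tilde h-\tilde g\tilde h'=\tilde W/r\ne0,$$
and similarly in the chart x = 1.

Every zero of $\tilde\mu$ is rational, so it is a zero of $\tilde\lambda$. If it has multiplicity e, then $\tilde W$ vanishes there to order at least e−1. Summing over the zeros gives
$$p+r\le(r+1)+(2r-2),$$
that is, r ≥ d. Hence r = d and equality holds throughout. ∎

Since $\deg\mu=3d-1$, Lemma 1 gives
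$$\sum_{P\in L\text{ vertex}}(m_P-3)=d-3.\tag{2}$$
Counting incidences, with sums over all vertices, gives
$$\sum m_P=3d(d+1),\qquad \sum(m_P-1)=3d(p+1)-(p^2+p+1)=2d^2+2d-1.$$
Therefore
$$\sum_{P\text{ vertex}}(m_P-3)=-3.\tag{3}$$

## 3. Poles, polars and weights

We write $\partial_v$ for the derivative in the direction of a vector v.

**Lemma 2.** *For each $L\in\mathcal A$ there is a point $L^*\notin L$ such that $\partial_{L^*}f_L=0$ on L.*

*Proof.* The coefficient of y in R/y is $\mu_1=x^pg_1-z^ph_1$. At a vertex $P\in L$, the polynomial R/y has multiplicity $m_P-1$. So $\mu_1$ has order at least $m_P-2$ there. Put $D=g_1h_0-g_0h_1$. Then
$$g_0\mu_1-g_1\mu=z^pD,\qquad h_0\mu_1-h_1\mu=x^pD.$$
By Lemma 1, W divides D. Their degrees are 2d−2 and 2d−1, so D/W is a linear form, possibly zero. Euler's identity gives
$$d\,(h_0\partial_xg_0-g_0\partial_xh_0)=zW,\qquad d\,(h_0\partial_zg_0-g_0\partial_zh_0)=-xW.$$
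Hence there are $a,b\in\mathbb F_p$ with
$$(g_1+a\partial_xg_0+b\partial_zg_0)\,h_0=(h_1+a\partial_xh_0+b\partial_zh_0)\,g_0 .$$
The bracketed forms have degree d−1, while $g_0,h_0$ are coprime of degree d. So both bracketed forms vanish. Take $L^*=(a:1:b)$. ∎

Fix such a point $L^*$ and call it the *pole* of L. Coordinates are *adapted to L* if $L=\{y=0\}$ and $L^*=(0:1:0)$. In adapted coordinates $g_1=h_1=0$.

In the chart z = 1, consider the affine vector field
$$X=(X_1,X_2)=(xf_3-f_1,\ yf_3-f_2).$$
It does not change when a multiple of $\mathbf x$ is added to f. So in coordinates adapted to L,
$$X=(xg-h,\ yg)=\big(\lambda(x)+O(y^2),\ \ y\,g_0(x)+O(y^3)\big).\tag{4}$$

We also have $\mu_1=0$, which says that $\sum_{M\in\mathcal A\setminus\{L\}}M(L^*)/M=0$ on L. Terms belonging to different vertices of L are singular at different points. Hence, for each vertex $P\in L$,
$$\sum_{M\ni P,\ M\ne L}\frac{M(L^*)}{M}=0\quad\text{on }L.\tag{5}$$
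In particular, **every neighbour of L passes through $L^*$.**

Define the *polar* of a vertex P to be the line
$$P^*=\sum_{M\in\mathcal A,\ M\not\ni P}\frac{M}{M(P)} .$$
This linear form has value $3d-m_P$ at P, and $p<3d-m_P<2p$. So $P^*$ is indeed a line, and $P\notin P^*$. If $P\in L$, evaluate at P the identities (5) for all the other vertices of L, and add them. This gives
$$P\in L\ \Longrightarrow\ L^*\in P^*.\tag{6}$$

**Weights.** The field $f_L$ induces a map $\phi=h_0/g_0$ from L to itself, whose fixed points are the vertices of L. The multiplier $\phi'(P)$ at a fixed point does not depend on the coordinate. By Lemma 1, $\phi'(P)\neq1$, and $\phi'(P)\ne0$ exactly when P is a node. Define
$$\gamma_L(P)=\frac1{1-\phi'(P)},\qquad u_L(P)=\frac{1-\gamma_L(P)}d .$$
We call $u_L(P)\in\mathbb F_p$ the *weight* of P on L. It is nonzero exactly at the nodes.

At a finite vertex a we have $\gamma_L(a)=g_0(a)/\lambda'(a)$. Moreover $\deg g_0<\deg\lambda$ as polynomials in x. Indeed, the degrees are d and d+1 if ∞ is not a vertex, and otherwise $\deg g_0<d=\deg\lambda$. Partial fractions give
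$$\frac{g_0-\lambda'}{\lambda}=-d\sum_{a\ne\infty}\frac{u_L(a)}{x-a}.\tag{7}$$
If we choose ∞ not to be a vertex, the left side is $-d/x+O(x^{-2})$ at infinity. Hence
$$\sum_{P\in L}u_L(P)=1.\tag{8}$$
In particular $\delta_L\ge1$.

For a vertex $P\in L$, choose the coordinate x on L so that P = 0 and $L\cap P^*=\infty$. Define the *moments*
$$\sigma_k(L,P)=\sum_{a\neq P}u_L(a)\,a^{-k}\qquad(k\ge1),$$
where $\infty^{-k}=0$. The coordinate is unique up to scaling, so the vanishing of a moment is well defined. In this coordinate, (7) reads
$$\frac{g_0-\lambda'}{\lambda}=-\frac{d\,u_L(P)}x+d\sum_{k\ge1}\sigma_k(L,P)\,x^{k-1}.\tag{9}$$

**Lemma 3.** *Let $P=L\cap M$ be a node. Then $L\cap P^*=M^*$ and $\sigma_1(L,P)=0$. In the coordinate above, λ has no $x^2$ term. Also $\gamma_L(P)\gamma_M(P)=1$, or equivalently*
$$\frac1{u_L(P)}+\frac1{u_M(P)}=d.\tag{10}$$

*Proof.* We have $M^*\in L$ and $L^*\in M$, and both points lie on $P^*$. Take $P=(0:0:1)$, $M^*=(1:0:0)$ and $L^*=(0:1:0)$. These coordinates are adapted to L, and also to M after exchanging x and y. By (4) for both lines, the linear part of X is $(\alpha x,\beta y)$ with αβ ≠ 0, and
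$$\lambda=\alpha x+O(x^3),\qquad g_0=\beta+O(x^2).$$
Thus $\gamma_L(P)=\beta/\alpha$ and, symmetrically, $\gamma_M(P)=\alpha/\beta$. The left side of (9) has no constant term, so $\sigma_1(L,P)=0$. ∎

## 4. Every line has at least three nodes

**Lemma 4.** *We have $\delta_L\ge3$ for all $L\in\mathcal A$.*

*Proof.* Suppose $\delta_L\le2$. Let $P=L\cap M$ be a node, and use the coordinates of Lemma 3. Since $\sigma_1(L,P)=0$, a second node can only be the point $\infty=M^*$.

Put $\gamma=\gamma_L(P)$ and $\kappa=\gamma-1\neq0$. Let ϑ be the operator $x\,\partial_x$. Write $\lambda=x\ell$ with $\ell=\sum\ell_jx^j$. Then $\ell_0\neq0$ and $d-1\le\deg\ell\le d$. By (7),
$$g_0=\lambda'+\kappa\ell=(\vartheta+\gamma)\ell.$$
Using $h_0=xg_0-\lambda$, we obtain
$$\mu=x^pg_0-x(\vartheta+\kappa)\ell,\qquad W/d=g_0(\lambda'-g_0)-\lambda g_0'=-\ell\cdot(\vartheta+\kappa)g_0 .$$
By Lemma 1, μ is a constant multiple of λW. So for some constant c,
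$$(\vartheta+\kappa)\ell\equiv c\,\ell^2\cdot(\vartheta+\kappa)(\vartheta+\gamma)\ell\pmod{x^{p-1}}.$$
The constant terms give $c\ell_0^2\gamma=1$. Put
$$\chi(j)=j^2+\kappa j+2\kappa(\kappa+1).$$
For 1 ≤ j ≤ d, comparing coefficients of $x^j$ expresses $\chi(j)\ell_j$ as a linear combination of products $\ell_{j_1}\ell_{j_2}\ell_{j_3}$ with $j_1+j_2+j_3=j$ and all $j_i<j$. This has the following consequence.

(∗) If k is the least positive exponent occurring in ℓ, then χ(k) = 0. If some exponent occurring in ℓ is not divisible by k, then the least such exponent is also a root of χ.

*Case $\delta_L=1$.* By (8), κ = −d = −1/2. So $\chi(j)=(j-1)(j+\frac12)$, whose roots in [1,d] are 1 and d−1. Lemma 3 gives $\ell_1=0$, so $\ell=\ell_0+\ell_{d-1}x^{d-1}$ by (∗). As γ = 1−d, the polynomial $g_0=\gamma\ell_0$ is a nonzero constant. Hence μ has degree p in x. As a form of degree p+d, it has a zero of order d at ∞. That point lies on d+1 lines of $\mathcal A$, contrary to our assumption. So no line has exactly one node.

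*Case $\delta_L=2$.* Let M and N be the neighbours of L. Then $M^*=L\cap N$ is a node, so the only possible neighbours of M are L and N. By the first case, both are neighbours of M. Likewise, the neighbours of N are exactly L and M.

By (8), on each of these three lines the values of γ at the two nodes add up to s := 2−d = 3/2. By Lemma 3, the numbers
$$\gamma_L(L\cap M),\qquad \gamma_M(M\cap N),\qquad \gamma_N(N\cap L)$$
are therefore permuted cyclically by the map $t\mapsto s-1/t$. The matrix $T=\begin{pmatrix}s&-1\\1&0\end{pmatrix}$ of this map satisfies $T^3=(s^2-1)T-sI$, and $s^2-1=5/4\ne0$. So every fixed point of $T^3$ is a fixed point of T.

Thus γ + 1/γ = 3/2, that is,
$$2\kappa^2+\kappa+1=0 .$$
It follows that $\chi(j)=(j+1)(j+\kappa-1)$, which has at most one root in [1,d]. By (∗), the greatest common divisor of the exponents occurring in ℓ is congruent to 1−κ modulo p.

Apply the same argument at the other node of L, with coordinate 1/x. Up to a scalar, this replaces ℓ by $x^{d-1}\ell(1/x)$. Since $\ell_0\ell_{d-1}\neq0$, the greatest common divisor of the exponents is unchanged. So both nodes have the same κ, and κ = −d/2 = −1/4 by (8). Then $0=2\kappa^2+\kappa+1=7/8$, which is false for p ≥ 23. ∎

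By Lemma 4, $L^*$ is a vertex. We write $m(L)=m_{L^*}$, so that
$$3\le\delta_L\le m(L)\le d .$$

## 5. Quasi-invariants and reciprocity

Let P be a vertex on m ≥ 3 lines $N_1,\dots,N_m$ of $\mathcal A$. Take P as the origin and $P^*$ as the line at infinity. Forms in x and y can then be regarded as forms on $P^*$. Put
$$Z_i=N_i\cap P^*,\qquad F=N_1\cdots N_m.$$
The form F is squarefree, with zeros $Z_i$. By (6), $N_i^*$ is a point of $P^*$ different from $Z_i$. So a linear change of x and y gives coordinates adapted to $N_i$. In those coordinates, (5) says that
$$F=a\,x^{m-1}y+O(y^3),\qquad a\ne0.\tag{11}$$

A binary form Θ is a *quasi-invariant at P* if $\partial_{N_i^*}\Theta$ vanishes at $Z_i$ for every i. Equivalently, for every i, the form Θ has no term linear in y in coordinates adapted to $N_i$.

**Lemma 5.**

(a) *At most m−2 of the lines $N_i$ have the same pole.*

(b) *If Λ is a nonzero linear form over $\overline{\mathbb F}_p$ and 1 ≤ k < p, then $\Lambda^k$ is not a quasi-invariant.*

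(c) *For 1 ≤ k ≤ m−3 there is a quasi-invariant $\Theta_k$ of degree k, possibly zero, such that for every i,*
$$\Theta_k(Z_i)=0\iff\sigma_k(N_i,P)=0.$$
*In particular, if m ≥ 4, then $\sigma_1(N_i,P)=0$ for all i.*

*Proof.* (a) Let $v\in P^*$. In coordinates with v = (0,1), the degree of F in y is m or m−1, which lies between 2 and p−1. So $\partial_v^2F$ is a nonzero form of degree m−2. By (11), it vanishes at $Z_i$ whenever $N_i^*=v$.

(b) Let v be the zero of Λ. By (a), at least two indices i satisfy $N_i^*\ne v$, and one of them also satisfies $Z_i\neq v$. For this index, $k\Lambda(N_i^*)\Lambda(Z_i)^{k-1}\ne0$.

(c) By (4), the polynomial $yX_1-xX_2$ is divisible by every $N_i$, so it has no terms of degree less than m. Hence
$$X=\rho\cdot(x,y)+(\text{terms of degree at least }m-1)$$
for a polynomial ρ of degree at most m−3. In coordinates adapted to $N_i$, equation (4) shows that ρ has no term linear in y, and that
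$$\lambda=x\rho(x,0)+O(x^{m-1}),\qquad g_0=\rho(x,0)+O(x^{m-2}).$$
The zeros of λ are simple, so ρ(0,0) ≠ 0. Therefore
$$\frac{g_0-\lambda'}\lambda=-\frac{\rho_x(x,0)}{\rho(x,0)}+O(x^{m-3}).$$

Let $\Theta_k$ be the homogeneous part of degree k of the power series $(x\rho_x+y\rho_y)/\rho$. This definition is invariant under linear changes of x and y. In coordinates adapted to $N_i$, the form $\Theta_k$ has no term linear in y, so it is a quasi-invariant. By (9),
$$\Theta_k(x,0)=-d\,\sigma_k(N_i,P)\,x^k\qquad(1\le k\le m-3).$$
Finally, $\Theta_1=0$ by (b). ∎

**Lemma 6.** *The polar of $L^*$ is L. In particular, distinct lines of $\mathcal A$ have distinct poles.*

*Proof.* Call L *degenerate* if all its neighbours have the same pole. The poles of the neighbours of L lie on L. By (6), they also lie on the polar of $L^*$. So the lemma holds for every nondegenerate line, and it suffices to show that no line is degenerate.

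Suppose otherwise, and choose a degenerate line L with $\delta=\delta_L$ minimal. Let $P\in L$ be the common pole of its neighbours. A nondegenerate neighbour must equal $P^*$. Since δ ≥ 3, some neighbour M is degenerate. The neighbours of M include L. So they all have pole $v=L^*$, and they all pass through $M^*=P$. There are $\delta_M\ge\delta$ of them.

By Lemma 5(a), $m_P\ge\delta+2$. Thus $\Theta_k$ is defined at P for 1 ≤ k < δ. The form $\partial_v\Theta_k$ has degree k−1 and at least δ zeros, so it vanishes. Hence $\Theta_k$ is a scalar multiple of a power of a linear form, and $\Theta_k=0$ by Lemma 5(b). Therefore $\sigma_k(L,P)=0$ for 1 ≤ k < δ.

Take a coordinate t on L with $L\cap P^*=0$ and P = ∞. Let $t_1,\dots,t_\delta$ be the nodes, with weights $u_1,\dots,u_\delta$. The sums $s_k=\sum_i u_it_i^k$ satisfy
$$s_0=1,\qquad s_1=\dots=s_{\delta-1}=0.$$
Every neighbour of L has its pole at t = ∞. So Lemma 3 gives $\sum_{j\ne i}u_j/(t_i-t_j)=0$ for every i. Multiply by $2u_it_i^{k+1}$ and sum over i:
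$$0=\sum_{i\ne j}u_iu_j\frac{t_i^{k+1}-t_j^{k+1}}{t_i-t_j}=\sum_{r=0}^ks_rs_{k-r}-(k+1)\sum_iu_i^2t_i^k .$$
It follows that $\sum_i(u_i^2-u_i)t_i^k=0$ for 0 ≤ k < δ. The Vandermonde determinant is nonzero, so $u_i^2=u_i$, and hence $u_i=1$, for all i. Now (8) gives δ ≡ 1 (mod p). This contradicts 3 ≤ δ ≤ d. ∎

## 6. Lines with equal weights

Call L *uniform* if $\delta_L=m(L)$ and every node of L has weight $1/\delta_L$.

**Lemma 7.** *Let $L\in\mathcal A$ and m = m(L).*

(a) *If m ≤ 4, or if there is a nonzero quadratic quasi-invariant at $L^*$, then L is uniform.*

(b) *If m = 5, then either L is uniform, or L has exactly three nodes, each of weight 1/3.*

(c) *Suppose that m ≥ 5 and that there is a nonzero cubic quasi-invariant at $L^*$. If m ≡ 2 (mod 3), then $\delta_L\le m-2$. Otherwise L is uniform.*

*Proof.* We use the notation of Section 5 at $P=L^*$. By Lemma 6, $P^*=L$, so the points $Z_i$ and $N_i^*$ are vertices of L. Every node of L is one of the $Z_i$. By Lemma 4, no $N_i^*$ is a node.

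*Step 1: if L is not uniform, there is a nonzero quasi-invariant G of degree m−2.*

No $Z_i$ lies on exactly three lines of $\mathcal A$. Indeed, if these lines were $L,N_i,N$, then (5) and $N_i(L^*)=0$ would give $N(L^*)=0$, so that $N=N_i$. Hence $\sigma_1(L,Z_i)=0$ by Lemmas 3 and 5(c). By (6), the polar of $Z_i$ meets L in $N_i^*$.

Put $w_i=u_L(Z_i)-1/m$. By (8), $\sum w_i=0$. So the vector $\sum w_i\nabla N_i/N_i$ has zero scalar product with (x,y), and
$$\sum_iw_i\frac{\nabla N_i}{N_i}=\frac GF\,(-y,x)$$
for a form G of degree m−2. A linear change of coordinates changes G only by a nonzero constant factor. Also, G = 0 if and only if L is uniform. Put t = y/x, and let $t_j$ be the coordinate of $Z_j$. Then
$$\frac{G(1,t)}{F(1,t)}=\sum_{t_j\neq\infty}\frac{w_j}{t-t_j}.\tag{12}$$

Now take coordinates adapted to $N_i$, so that $t_i=0$ and $N_i^*=\infty$. Equation (11) gives $\sum_{j\ne i}1/t_j=0$. The equation $\sigma_1(L,Z_i)=0$ gives $\sum_{j\ne i}u_L(Z_j)/t_j=0$. So (12) equals $w_i/t+O(t)$. By (11), $G(1,t)=aw_i+O(t^2)$. Hence G is a quasi-invariant.

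*Step 2: every quasi-invariant Θ of degree k ∈ {2,3} satisfies*
$$\Theta_{xx}F_{yy}-2\Theta_{xy}F_{xy}+\Theta_{yy}F_{xx}=0,\qquad \Theta_xG_y-\Theta_yG_x=0.\tag{13}$$

The left sides are the second transvectant and the Jacobian. A linear change of coordinates changes them only by nonzero constant factors. In coordinates adapted to $N_i$, the forms $F_{xx},F_{yy},\Theta_{xy},\Theta_y,G_y$ all vanish on y = 0. So both left sides vanish at all m points $Z_i$. Their degree is m+k−4 < m, which proves (13).

In the rest of this proof we allow coordinates over $\overline{\mathbb F}_p$. All exponents that occur are less than p.

*Step 3: proof of (a).*

Let Θ be a nonzero quadratic quasi-invariant. By Lemma 5(b) we may take Θ = xy. Then (13) gives $F_{xy}=0$. So $F=ax^m+by^m$, with ab ≠ 0 because F is squarefree. Quasi-invariance of xy says that $N_i^*$ has coordinate $-t_i$.

Suppose G ≠ 0. Then the equation $xG_x=yG_y$ from (13) forces m to be even. So the zeros of F are permuted by $t\mapsto-t$, and every $Z_i$ is some $N_j^*$. Then L has no nodes, a contradiction. Thus L is uniform.

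If m = 4 and G ≠ 0, this argument applied to Θ = G gives a contradiction. If m = 3, then G = 0 by Lemma 5(b).

*Step 4: proof of (c).*

By Lemma 5(b), we may take $\Theta=x^2y$ or $\Theta=x^3-y^3$.

In the first case, (13) gives $yF_{yy}=2xF_{xy}$. Since m(m−1) and (m−1)(m−4) are nonzero in $\mathbb F_p$, the coefficients of $y^m$ and $xy^{m-1}$ in F vanish. Then $x^2$ divides F, which is impossible.

So $\Theta=x^3-y^3$ and $xF_{yy}=yF_{xx}$. Writing $F=\sum c_ix^iy^{m-i}$, we get
$$c_2=0,\qquad (m-i)(m-i-1)\,c_i=(i+3)(i+2)\,c_{i+3}\quad(0\le i\le m-3).\tag{14}$$
Thus no exponent of x in F is congruent to 2 modulo 3. By symmetry, the same holds for y.

If m ≡ 2 (mod 3), it follows that xy divides F. So (1:0) and (0:1) are among the $Z_i$. By quasi-invariance of $x^3-y^3$, if $Z_i$ is one of these two points, then $N_i^*$ is the other. Neither point is therefore a node, and $\delta_L\le m-2$.

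If L is not uniform, write $G=\sum b_ix^iy^{m-2-i}\ne0$. By (13), $x^2G_y+y^2G_x=0$. Hence
$$b_1=b_2=0,\qquad (i+3)\,b_{i+3}=-(m-2-i)\,b_i.$$
So all exponents of x in G are divisible by 3. By symmetry, so are all exponents of y. Thus m ≡ 2 (mod 3). This proves (c).

*Step 5: proof of (b).*

Let m = 5 and G ≠ 0, and apply Step 4 to Θ = G. Up to scalars, $G=x^3-y^3$ and, by (14), $F=xy(x^3+y^3)$. Since $\delta_L\ge3$, the nodes are exactly the three roots of $t^3=-1$. The function $(1-t^3)/(t(1+t^3))$ has the same residue at all three. By (12) the three weights are equal, and by (8) each is 1/3. ∎

## 7. Proof of the Theorem

Give each line the rational number
$$\omega(L)=\frac{m(L)-3}{\delta_L}\ge0 .$$
Let ν be the total number of nodes. The poles are distinct by Lemma 6, so (3) gives
$$\sum_{\text{nodes }L\cap M}\big(\omega(L)+\omega(M)\big)=\sum_{L\in\mathcal A}(m(L)-3)\le\sum_{m_P\ge3}(m_P-3)=\nu-3 .$$
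Hence there are neighbours L and $M_0$ with
$$\omega(L)+\omega(M_0)<1,\qquad\omega(L)<\tfrac12.\tag{15}$$
Put $\delta=\delta_L$. Then $2(m(L)-3)<\delta\le m(L)$. So m(L) ≤ 5, and δ = 5 if m(L) = 5. By Lemma 7(a) and (b), L is uniform, and δ ∈ {3,4,5}.

Let M be any neighbour of L. By (10), the weight of L∩M on M is 1/(d−δ). Both $\delta_M$ and d−δ lie in [1,d], so (8) gives:
$$\text{if all nodes of }M\text{ have the same weight, then }\delta_M=d-\delta\ge7.\tag{16}$$
By Lemma 7(a) and (b), it follows that m(M) ≥ 6. So Lemma 5(c) applies at the vertex $M^*\in L$ for k = 1, 2, 3. The polar of this vertex is M.

Take a coordinate t on L with L∩M = 0 and $M^*=\infty$. Let $t_1,\dots,t_{\delta-1}$ be the other nodes of L. They are finite and nonzero, and
$$\sigma_k(L,M^*)=\frac1\delta\sum_jt_j^k .$$
Lemmas 5(c) and 3 give
$$\sum_jt_j=0,\qquad\sum_j1/t_j=0.\tag{17}$$

**Case δ = 3 or 5.** We first show that $\sigma_2(L,M^*)\neq0$ for every neighbour M. If δ = 3, the $t_j$ are ±a, and this is clear.

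If δ = 5, then (17) shows that $\prod_j(t-t_j)$ is an even polynomial, so the $t_j$ are ±a, ±b. Since M is arbitrary, each node of L is fixed by a projective involution that exchanges the other four nodes in pairs.

Suppose that $a^2+b^2=0$ for some M. After scaling, the nodes are 0, ±1, ±i, where $i^2=-1$. In the coordinate s = (1+t)/(1−t) they become ∞, 0, 1, i, −i. An involution fixing ∞ has the form $s\mapsto c-s$. So {0, 1, i, −i} splits into two pairs with equal sums. This forces 2i = ±1 and hence p = 5, a contradiction. So $\sigma_2(L,M^*)\ne0$ in this case too.

By Lemma 5(c), there is a nonzero quadratic quasi-invariant at $M^*$. By Lemma 7(a) and (16), every neighbour M is uniform, with m(M) = d−δ. The δ poles $M^*$ are distinct vertices of L. In (2), the δ nodes contribute −1 each, and all other terms are nonnegative. Therefore
$$\delta(d-\delta-3)-\delta\le d-3 .$$
This gives d ≤ 9 if δ = 3, and d ≤ 10 if δ = 5. Both contradict d ≥ 12.

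**Case δ = 4.** Take $M=M_0$ and put m = m(M) ≥ 6. Since ω(L) = 1/4, (15) gives ω(M) < 3/4.

By (17), the first two elementary symmetric functions of $t_1,t_2,t_3$ vanish. So $\sum t_j^3=3t_1t_2t_3\ne0$. By Lemma 5(c), there is a nonzero cubic quasi-invariant at $M^*$, and Lemma 7(c) applies to M.

If m ≡ 2 (mod 3), then $\omega(M)\ge(m-3)/(m-2)\ge3/4$, a contradiction.

So m ≢ 2 (mod 3) and M is uniform. By (16), m = d−4. The inequality (m−3)/m < 3/4 gives m ≤ 11, so p ≤ 29. Thus p is 23 or 29, and m is 8 or 11. Both values are congruent to 2 modulo 3, a contradiction.

So the assumption that $m_P\le d$ for all P is false. The blocking set therefore has d+1 = (p+3)/2 collinear points, and it is a projective triangle by [6]. ∎

*Remark.* Both sporadic primes are visible in the proof. The prime 7 appears at the end of Lemma 4. The prime 13 corresponds to d = 7 = 4+3, where (10) allows a uniform line with four nodes to be a neighbour of the exceptional line in Lemma 7(b).

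## 8. Proof of Corollary B

The first step is the classical reduction to blocking sets; see [3, 9]. Let $\mathcal S$ be a maximal partial spread with $p^2+1-s$ lines, where s > 0. Call the uncovered points *holes*. Call a plane *rich* if it contains no line of $\mathcal S$. There are s(p+1) rich planes, and each contains p+s holes.

A line outside $\mathcal S$ with k holes meets p+1−k lines of $\mathcal S$, and these span distinct planes with it. So it lies in exactly k rich planes. Hence the holes in a rich plane form a blocking set, which is nontrivial by maximality. By [1], s ≥ d+1, where d = (p+1)/2 ≥ 9.

Suppose that s = d+1. By Corollary A, the holes in each rich plane form a projective triangle. Call a line *long* if it has d+1 holes. Each rich plane contains exactly three long lines, the sides of its triangle. Each long line lies in s rich planes. So there are 3(p+1) = 6d long lines.

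On a side of a projective triangle, the holes are the zeros of a form $\Phi=x^dy-cxy^d$ with c ≠ 0, and the two corners are the zeros of xy. The fourth transvectant of Φ with itself is a covariant of Φ. Up to a constant it equals
$$\Phi_{xxxx}\Phi_{yyyy}-4\Phi_{xxxy}\Phi_{xyyy}+3\Phi_{xxyy}^2=-c\,d^2(d-1)^3(d-2)^2(d-5)\,(xy)^{d-3}\ne0 .$$
So the two corners on a long line are determined by its holes. They do not depend on the rich plane chosen.

The long lines are thus the edges of a simple graph on the corners, and every edge lies in at least d+1 triangles. This graph has minimum degree at least d+2, so it has at least $\binom{d+3}2$ edges. But $\binom{d+3}2>6d$ for d ≥ 7, a contradiction. Hence s ≥ d+2 = (p+5)/2. ∎
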